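# Vanishing of the $L^2$-Betti numbers of braided C\*-tensor categories and application to compact quantum groups.

Claude

*Autonomous unpublished manuscript*

**Abstract:**

The $L^2$-Betti numbers of an infinite abelian group are zero. We prove the same statement, in all degrees, for every braided rigid C\*-tensor category with infinitely many irreducible objects. The braiding need not be unitary, and the category need not be amenable. The main step compares the eigenvalues of two periodic braids by means of a Riemann-Hilbert problem. As applications, we obtain the vanishing for the $q$-deformations of all compact semisimple Lie groups, and for all infinite coquasitriangular compact quantum groups of Kac type.

## Introduction

The $L^2$-Betti numbers of an arbitrary countable group were defined by J. Cheeger and M. Gromov [2], who proved that they vanish when the group has an infinite amenable normal subgroup. S. Popa, D. Shlyakhtenko and S. Vaes [19] later defined them for subfactors and for rigid C\*-tensor categories, using the homology of the tube algebra. D. Kyed, S. Raum, S. Vaes and M. Valvekens [11] showed that this definition contains the one for unimodular discrete quantum groups.

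Two kinds of vanishing theorems are known. The first concerns the infinite amenable categories [19], and M. Valvekens [21] extended it to the categories with an almost normal subcategory of this kind. By a result of R. Longo and J.E. Roberts [12], it covers the unitary braidings. The second concerns the Temperley-Lieb-Jones categories and their relatives, and rests on computations in these examples. See R. Vergnioux [22], B. Collins, J. Härtel, A. Thom [3], and [11], [19]. These results leave out the categories $\mathrm{Rep}\,G_q$ for $G$ simple of rank at least two and $q\neq 1$, which are braided and have property (T) [1].

In this paper, we prove that a braiding is always sufficient: an infinite braided rigid C\*-tensor category has all its $L^2$-Betti numbers equal to zero.

As for a group with a center, a braiding gives central elements, which act on the homology by scalars. The difficulty is to show that these scalars are not joint eigenvalues in the regular representation. For $G_q$ one could use the Plancherel formula of C. Voigt and R. Yuncken [23], but no such formula is available for a general category. We work instead on the subspace fixed by the twist, where the moments of the central elements are limits of Frobenius-Schur indicators. We first show that these moments are square summable, by interleaving two tensor powers with the braiding. We then show that the fusion algebra acts on this subspace by a $*$-representation. This follows from a result on braid group representations, which we prove with logarithmic connections.

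**Notations:** $\mathcal C$ is a strict rigid C\*-tensor category with simple unit $\mathbf 1$, direct sums and subobjects (see [15]). We fix a set $\mathrm{Irr}$ of representatives of the irreducible objects, and call $\mathcal C$ infinite if $\mathrm{Irr}$ is infinite.

The tensor product of objects is written $xy$, and the tensor powers $x^n$.

The morphisms $t_x:\mathbf 1\to\bar xx$ and $\bar t_x:\mathbf 1\to x\bar x$ are a standard solution of the conjugate equations. We put $\mathrm{Tr}_x(f)=t_x^*(1\otimes f)t_x$ and $d(x)=\mathrm{Tr}_x(1)$.

Braidings and half-braidings are not assumed unitary. A braiding $c$ gives two other braidings:
$$b_{x,y}=c_{y,x}^{-1},\qquad c^\dagger_{x,y}=(c_{x,y}^*)^{-1}.$$

For an invertible matrix $R$, we put $\mathrm{ph}(R)=\sum\mu/|\mu|$, where $\mu$ runs over the eigenvalues of $R$ with multiplicities.

## 1 Central elements of the tube algebra.

We recall the definition of the $L^2$-Betti numbers, and reduce their vanishing to a property of some central elements.

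### 1.1 Definition of the $L^2$-Betti numbers.

We refer to S.K. Ghosh, C. Jones [6] and to [19] for this subsection. For objects $x,y$, the space $\mathcal A(x,y)$ is spanned by symbols $[V]_Y$, linear in $V\in\mathrm{Hom}(Yy,xY)$, with the relations:
$$[(1\otimes f)V]_Y=[V(f\otimes 1)]_{Y'},\qquad V\in\mathrm{Hom}(Yy,xY'),\quad f\in \mathrm{Hom}(Y',Y).\tag{1}$$
The product, the involution and, for $x=y$, the trace are:
$$\begin{aligned}
[V]_Y[W]_Z&=[(V\otimes 1)(1\otimes W)]_{YZ},\\
[V]_Y^*&=[(t_Y^*\otimes 1)(1\otimes V^*\otimes 1)(1\otimes\bar t_Y)]_{\bar Y},\\
\tau([V]_Y)&=\sum_v\mathrm{Tr}_x\big((1\otimes v^*)V(v\otimes 1)\big),
\end{aligned}$$
where $v$ runs over an orthonormal basis of $\mathrm{Hom}(\mathbf 1,Y)$. The trace $\tau$ is positive and faithful. The unit $p_x$ of $\mathcal A(x,x)$ has trace $d(x)$.

The tube algebra is $\mathcal A=\bigoplus_{i,j\in\mathrm{Irr}}\mathcal A(i,j)$. It acts by bounded operators on $L^2(\mathcal A,\tau)$, and generates a semifinite von Neumann algebra $\mathcal M$.

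The corner $\mathcal A(\mathbf 1,\mathbf 1)$ is the fusion algebra, and the classes $[Z]$, $Z\in\mathrm{Irr}$, form an orthonormal basis of it. The character $\varepsilon$ of $\mathcal A$ is given by $\varepsilon([Z])=d(Z)$, and is zero on the other $\mathcal A(i,j)$.

Let $L^0$ be the algebraic sum of the spaces $L^2(\mathcal A)p_j$. The $L^2$-Betti numbers are:
$$\beta_n^{(2)}(\mathcal C)=\dim_{\mathcal M}\mathrm{Tor}_n^{\mathcal A}(L^0,\mathbb C_\varepsilon).$$
Here $\dim_{\mathcal M}H$ is the supremum of $\tau(p)\dim_{p\mathcal Mp}(pH)$ over the projections $p$ of finite trace [10]. The last dimension is the supremum of the dimensions of the finitely generated projective submodules [13].

### 1.2 The twist and the half-braidings.

A family of elements $u^x\in\mathcal A(x,x)$ is called central if $u^xa=au^y$ for all $a\in\mathcal A(x,y)$.

Let $\mathcal Z(\mathcal C)$ be the Drinfeld center. An object of $\mathcal Z(\mathcal C)$ is an object $Y$ of $\mathcal C$ with natural isomorphisms $\sigma_x:Yx\to xY$ such that $\sigma_{xy}=(1\otimes\sigma_y)(\sigma_x\otimes 1)$. We put:
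$$\theta_x=[1_{xx}]_x,\qquad z_Y^x=[\sigma_x]_Y.$$
If $\mathcal C$ is braided and $X\in\mathcal C$, we denote by $X$ and $X^\dagger$ the objects of $\mathcal Z(\mathcal C)$ given by $c_{X,\cdot}$ and $c^\dagger_{X,\cdot}$.

**Lemma 1.1** *The families $\theta$ and $z_Y$ are central, and each $\theta_x$ is unitary. We have $z_{Y\oplus Y'}=z_Y+z_{Y'}$ and $z_{YY'}=z_Yz_{Y'}$. If $\mathcal C$ is braided, then $z_X^*=z_{\bar X^\dagger}$.*

**Proof:** Let $V\in\mathrm{Hom}(Zy,xZ)$. Relation (1) with $f=V$ gives:
$$\theta_x[V]_Z=[1\otimes V]_{xZ}=[V\otimes 1]_{Zy}=[V]_Z\theta_y.$$
We have $\theta_x^*=[\bar t_xt_x^*]_{\bar x}$, and this is the inverse of $\theta_x$ by (1) and the conjugate equations. The naturality of $\sigma$ gives:
$$(1\otimes\sigma_Z)(\sigma_x\otimes 1)(1\otimes V)=(V\otimes 1)(1\otimes\sigma_y)(\sigma_Z\otimes 1).$$
By (1) with $f=\sigma_Z$, it follows that $z_Y$ is central. The formulas for sums and products follow from the definitions. The last formula holds because $c^\dagger$ is a braiding, so that
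$$c^\dagger_{\bar X,x}=(t_X^*\otimes 1)\big(1\otimes (c^\dagger_{X,x})^{-1}\otimes 1\big)(1\otimes\bar t_X).\qquad\square$$

### 1.3 Action on the homology.

The next proposition is a form of the classical lemma of Wigner.

**Proposition 1.1** *Assume that, for each $x\in\mathrm{Irr}$, zero is the only projection $e\in p_x\mathcal Mp_x$ such that*
$$\theta_xe=e,\qquad z_Y^xe=d(Y)e\quad\text{for all }Y\in\mathcal Z(\mathcal C).\tag{2}$$
*Then $\beta_n^{(2)}(\mathcal C)=0$ for all $n\geq 0$.*

**Proof:** Let $H=\mathrm{Tor}_n^{\mathcal A}(L^0,\mathbb C_\varepsilon)$, and let $u$ be one of the central families $\theta-1$ and $z_Y-d(Y)$. It acts naturally on left and on right $\mathcal A$-modules, and the two actions agree on a tensor product over $\mathcal A$. It acts by zero on $\mathbb C_\varepsilon$. So the right multiplication by $u$ on $L^0$ induces zero on $H$.

Let $\bar p_i$ be the central support of $p_i$. As $u^i$ is central in $p_i\mathcal Mp_i$, there is a central element $\hat u_i$ of $\mathcal M\bar p_i$ with $\hat u_ip_i=u^i$. We have $\hat u_i\xi=\xi u^j$ for $\xi\in\mathcal Mp_i\mathcal Mp_j$. By density, $\hat u_i\xi=\bar p_i\xi u^j$ for all $\xi\in L^2(\mathcal A)p_j$. Thus $\hat u_iH=0$.

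Let $e_0$ be the largest projection of $\mathcal M$ annihilated by all the $\hat u_i$. It is central, and each $e_0p_x$ satisfies (2). So $e_0=0$. A finitely generated projective submodule of $pH$ embeds in some $(p\mathcal Mp)^k$ and is annihilated by all the $\hat u_i$. Hence it is zero. $\square$

## 2 Rotation operators.

We compute the numbers $\tau(z_Y^x\theta_x^n)$. They are the generalized Frobenius-Schur indicators, introduced for fusion categories by S.-H. Ng and P. Schauenburg [16].

### 2.1 A trace formula.

For objects $P,Q$, the rotation is the isomorphism:
$$r_P:\mathrm{Hom}(\mathbf 1,PQ)\to\mathrm{Hom}(\mathbf 1,QP),\qquad r_P(w)=(t_P^*\otimes 1)(1\otimes w\otimes 1)t_P.$$
It is natural in $P$ and in $Q$, and $r_{PP'}=r_{P'}r_P$. For $Y\in\mathcal Z(\mathcal C)$, put:
$$T_P=r_P\circ(\sigma_P\otimes 1):\mathrm{Hom}(\mathbf 1,YPQ)\to\mathrm{Hom}(\mathbf 1,YQP).$$
Then $T_{PP'}=T_{P'}T_P$. For a fixed object $x$ and $n\geq1$, we denote by $R_{Y,n}$ the operator $T_x$ on $\mathrm{Hom}(\mathbf 1,Yx^n)$.

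**Proposition 2.1** *We have $\tau(z_Y^x\theta_x^n)=\mathrm{Tr}(R_{Y,n})$. Moreover, for $x$ and $Y$ fixed:*
$$\tau(z_Y^x\theta_x^n)=\mathrm{ph}(R_{Y,n})+O(1/n).\tag{3}$$

**Proof:** We have $z_Y^x\theta_x^n=[\sigma_x\otimes 1]_{Yx^n}$. In the definition of $\tau$, the term of index $v$ is $v^*R_{Y,n}(v)$. This gives the first equality.

The operator $T_P$ on $\mathrm{Hom}(\mathbf 1,YP)$ is natural in $P$. By the Yoneda lemma, it is the composition with $\vartheta\otimes 1$, for an automorphism $\vartheta$ of $Y$ which does not depend on $P$. In particular:
$$R_{Y,n}^{\,n}=\vartheta\otimes 1.\tag{4}$$
On $\mathrm{Hom}(\mathbf 1,YPQ)$ we have $T_P(\vartheta\otimes1)=T_PT_QT_P=(\vartheta\otimes1)T_P$. As $Q$ is arbitrary, this gives $\sigma_P(\vartheta\otimes 1)=(1\otimes\vartheta)\sigma_P$. So $\vartheta$ is a morphism of $\mathcal Z(\mathcal C)$.

We can therefore write $Y=\bigoplus_\lambda Y_\lambda$ in $\mathcal Z(\mathcal C)$, where $\vartheta$ has the single eigenvalue $\lambda\ne0$ on $Y_\lambda$. By (4), all the eigenvalues of $R_{Y_\lambda,n}$ have modulus $|\lambda|^{1/n}$. Hence:
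$$\mathrm{ph}(R_{Y,n})=\sum_\lambda|\lambda|^{-1/n}\,\tau(z^x_{Y_\lambda}\theta_x^n).$$
Since $\theta_x$ is unitary, the traces on the right are bounded independently of $n$. This proves (3). $\square$

### 2.2 The rotation as a braid.

In the rest of this section, $\mathcal C$ is braided, $x$ is irreducible and $n\geq2$.

The functors $Q\mapsto\mathrm{Hom}(\mathbf 1,xQ)$ and $Q\mapsto\mathrm{Hom}(\mathbf 1,Qx)$ are both represented by the irreducible object $\bar x$. So two natural isomorphisms between them are proportional, and we have:

**Lemma 2.1** *On $\mathrm{Hom}(\mathbf 1,xQ)$, the rotation $r_x$, the composition with $b_{x,Q}$ and the composition with $c_{x,Q}$ differ by non-zero scalars which do not depend on $Q$.*

Write $r_x=\kappa\, b_{x,Q}$, and put $\delta=b_{x,x^{n-1}}\in\mathrm{End}(x^n)$. For $Y\in\mathcal Z(\mathcal C)$ we obtain:
$$R_{Y,n}=\kappa\,(1_Y\otimes\delta)(c_{Y,x}^{-1}\sigma_x\otimes 1).$$
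In particular, for objects $V,W$ of $\mathcal C$:
$$R_{V,n}=\kappa\,(1_V\otimes\delta),\qquad R_{VW^\dagger,n}=\kappa\,(1_{VW}\otimes\delta)\big(1_V\otimes(c_{W,x}^*c_{W,x})^{-1}\otimes 1\big).\tag{5}$$

### 2.3 Interleaving of two rotations.

A. Joyal and R. Street [8] have shown that the tensor product $\mathcal C\times\mathcal C\to\mathcal C$ is a monoidal functor, with constraint:
$$J=1\otimes c_{P',Q}\otimes 1:PP'QQ'\to PQP'Q'.$$
Put $y=x\bar x$. By iteration we get isomorphisms $S_n:y^n\to x^n\bar x^n$, such that $S_n=J(1\otimes S_{n-1})=J(S_{n-1}\otimes 1)$. Such an interleaving was used by C. Ospel [18] to factorize the quantum shuffle product. Here it splits a rotation into two rotations.

**Proposition 2.2** *There is a constant $C_x$ such that, for all $n\geq 2$:*
$$\sum_{Z\in\mathrm{Irr}}|\mathrm{ph}(R_{Z,n})|^2\leq C_x^2.$$

**Proof:** Let $\delta_Z$ be the operator given by $\delta$ on $\mathrm{Hom}(\bar Z,x^n)$. By (4), the eigenvalues of $R_{Z,n}$ all have the same modulus. So (5) gives:
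$$|\mathrm{ph}(R_{Z,n})|^2=\mathrm{Tr}(R_{Z,n})\,\mathrm{Tr}(R_{Z,n}^{-1})=\mathrm{Tr}(\delta_Z)\,\mathrm{Tr}(\delta_Z^{-1}).\tag{6}$$

We write $\sim$ for equality up to a non-zero scalar which does not depend on $n$. Lemma 2.1, applied to $x$ and to $\bar x$, gives on $\mathrm{Hom}(\mathbf 1,y^n)$:
$$r_y=r_{\bar x}r_x\sim b_{y,y^{n-1}}(b_{\bar x,x}b_{x,\bar x}\otimes 1).$$
In the braid group on four strands, with generators $s_1,s_2,s_3$, we have:
$$s_2^{-1}(s_2s_1s_3s_2)s_1^2=s_1s_3(s_2s_1^2s_2)s_2^{-1}.$$
We evaluate this equality with the braiding $b$ on the objects $x,\bar x,x^{n-1},\bar x^{n-1}$. The braid $s_2^{-1}$ gives $J$, so we obtain:
$$S_nr_yS_n^{-1}\sim(\delta\otimes b_{\bar x,\bar x^{n-1}})(b_{\bar x,x^n}b_{x^n,\bar x}\otimes 1)=(\delta\otimes1)\,b_{\bar x,x^n\bar x^{n-1}}\,(b_{x^n,\bar x}\otimes 1).$$
By Lemma 2.1, we may replace the middle factor by $c_{\bar x,x^n\bar x^{n-1}}$. As $c_{\bar x,x^n}b_{x^n,\bar x}=1$, we find:
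$$S_nr_yS_n^{-1}\sim\delta\otimes c_{\bar x,\bar x^{n-1}}\qquad\text{on }\mathrm{Hom}(\mathbf 1,x^n\bar x^n).$$

The morphism $c_{\bar x,\bar x^{n-1}}$ is the transpose of the inverse of $\delta'=b_{x^{n-1},x}$. So, under the identification $\mathrm{Hom}(\mathbf 1,x^n\bar x^n)\simeq\mathrm{End}(x^n)$, the last operator is $f\mapsto\delta f\delta'^{-1}$. The braids $\delta$ and $\delta'$ are conjugate by the half twist. Thus:
$$\mathrm{Tr}(r_y)\sim\sum_{Z\in \mathrm{Irr}}\mathrm{Tr}(\delta_Z)\,\mathrm{Tr}(\delta_Z^{-1}).$$
By Proposition 2.1, $|\mathrm{Tr}(r_y)|=|\tau(\theta_y^n)|\leq d(y)$. With (6), this proves the proposition. $\square$

## 3 Positive representations of a braid group.

By (5), the operators $R_{VW,n}$ and $R_{VW^\dagger,n}$ differ by a positive factor. We show that this factor does not change the arguments of the eigenvalues.

### 3.1 Statement of the result.

Let $n\geq 2$, and let $s_0,\dots,s_{n-1}$ be the generators of the braid group on $n+1$ strands. Let $B_{1,n}$ be the subgroup of the braids whose first strand returns to its place. It is the fundamental group of the space of pairs $(w,A)$, where $A\subset\mathbb C$ has $n$ elements and $w\in\mathbb C\setminus A$. The base point is a real configuration $w<a_1<\dots<a_n$.

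The motions of $w$ alone form a normal subgroup $F=\pi_1(\mathbb C\setminus A,w)$. We put:
$$g_j=s_0s_1\cdots s_{j-1}s_{j-1}\cdots s_1s_0\quad(1\le j\le n),\qquad\delta=s_{n-1}\cdots s_1,\qquad\gamma=\delta g_1.$$
The element $g_j$ of $F$ is the loop around $a_1,\dots,a_j$.

The following facts are classical (see [7]). The braid $\gamma^n$ is the full twist, which is central, and:
$$\delta^n=\gamma^ng_n^{-1}.\tag{7}$$
Let $\mu_n$ be the set of the $n$-th roots of unity. After a change of base point to $(0,\mu_n)$, the braid $\gamma$ is the rigid rotation by one $n$-th of a turn.

**Definition 3.1** *A representation $\rho$ of $B_{1,n}$ on a finite dimensional Hilbert space $E$ is called positive if $\rho(g_1),\dots,\rho(g_n)$ are positive definite operators.*

**Theorem 3.1** *If $\rho$ is positive, the eigenvalues of $\rho(\delta)$ and of $\rho(\gamma)$ have the same arguments, with the same multiplicities.*

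**Remark:** For the representations which come from a quantum group, such arguments are found by letting $q$ tend to $1$, as in the work of M. Rosso and V. Jones [20]. Here there is no parameter, and we have to construct one.

We fix a positive representation $\rho$. It defines a local system on the space of pairs $(w,A)$, whose restriction to $\mathbb C\setminus A$ is denoted by $\mathbb L_A$.

**Lemma 3.1** *The monodromy of $\mathbb L_A$ along any simple closed curve has positive eigenvalues.*

**Proof:** Assume that the curve surrounds $j\geq 1$ points of $A$. An isotopy of the plane moves $A$ to the base configuration, and the curve to the standard curve around $a_1,\dots,a_j$. So the curve is conjugate in $B_{1,n}$ to $g_j^{\pm1}$. $\square$

In particular, $\mathbb L_A$ has a unique extension to a vector bundle $\mathcal E_A$ on $\mathbb P^1$, with a logarithmic connection whose residues have purely imaginary eigenvalues (P. Deligne [4]). The degree of $\mathcal E_A$ is minus the sum of the traces of the residues. It is an integer and it is purely imaginary, so it is zero. Thus $\mathcal E_A$ is trivial if and only if $H^0(\mathcal E_A(-\infty))=0$.

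### 3.2 Real configurations.

The following argument is the vanishing lemma for Riemann-Hilbert problems with positive jumps (see X. Zhou [24]).

**Lemma 3.2** *For the real base configuration $A$, the bundle $\mathcal E_A$ is trivial.*

**Proof:** We trivialize $\mathbb L_A$ on the upper and on the lower half-plane, so that the two trivializations agree along $]-\infty,a_1[$. A section of $\mathcal E_A(-\infty)$ gives two holomorphic functions $f_+$ and $f_-$ on these half-planes, with values in $E$. They extend to $\mathbb R\setminus A$, where $f_-=Mf_+$. The matrix $M$ is $1$ on the first interval and $\rho(g_j)^{\pm1}$ on the interval which follows $a_j$. So $M$ is positive definite.

The residues have purely imaginary eigenvalues. Hence, for some $k$, the functions $f_\pm$ are $O(|\log|w-a_j||^k)$ near $a_j$, and $O(|w|^{-1}\log^k|w|)$ near $\infty$. We can apply the Cauchy theorem to the function $\langle f_+(w),f_-(\bar w)\rangle$, which is holomorphic on the upper half-plane. It gives:
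$$\int_{\mathbb R}\langle f_+(w),M(w)f_+(w)\rangle\,dw=0.$$
Thus the section is zero. $\square$

### 3.3 Arbitrary configurations.

In an isomonodromic family, the bundle can fail to be trivial along a divisor (B. Malgrange [14]). In our case this divisor is empty.

We need three formulas. Let $D=\bigcup D_i$ be a divisor with simple normal crossings on a smooth projective surface $S$. Let $\mathcal E$ be a vector bundle with a flat connection, logarithmic along $D$, with residues $\Gamma_i$. The residues commute at the crossing points. By M. Ohtsuki [17] (see also H. Esnault, E. Viehweg [5, Appendix B]):
$$c_1(\mathcal E)=-\sum_i\mathrm{Tr}(\Gamma_i)[D_i],\tag{8}$$
$$2\,\mathrm{ch}_2(\mathcal E)=\sum_i\mathrm{Tr}(\Gamma_i^2)\,D_i^2+\sum_{i\neq j}\ \sum_{P\in D_i\cap D_j}\mathrm{Tr}(\Gamma_i\Gamma_j)(P).\tag{9}$$
Let $\mathcal E_{i,\lambda}\subset\mathcal E|_{D_i}$ be the generalized eigenbundle of $\Gamma_i$ for the eigenvalue $\lambda$, and let $m_{i,\lambda}$ be its rank. Then:
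$$\deg\mathcal E_{i,\lambda}=-\lambda\, m_{i,\lambda}\,D_i^2-\sum_{j\neq i}\ \sum_{P\in D_i\cap D_j}\mathrm{Tr}\big(\Gamma_j|\mathcal E_{i,\lambda}(P)\big).\tag{10}$$
Indeed, a local equation $f$ of $D_i$ gives a connection on $\mathcal E|_{D_i}$, obtained by removing the term $\Gamma_i\,df/f$. By flatness it preserves $\mathcal E_{i,\lambda}$. If $f$ is multiplied by a unit $g$, the induced connection on $\det\mathcal E_{i,\lambda}$ changes by $-\lambda m_{i,\lambda}\,dg/g$. The residue theorem then gives (10).Comparing (9) and (10), we get:
$$2\,\mathrm{ch}_2(\mathcal E)=-\sum_{i,\lambda}\lambda\deg\mathcal E_{i,\lambda}.\tag{11}$$

**Proposition 3.1** *The bundle $\mathcal E_A$ is trivial for every $A$.*

**Proof:** We order $A$, and join it to the real base configuration by a complex line in $\mathbb C^n$. Outside a finite set $\Sigma\subset\mathbb P^1$ of parameters, this gives a family of projective lines with $n+1$ distinct marked points, the last one being $\infty$.

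The classifying map extends to a morphism from $\mathbb P^1$ to the moduli space $\overline M_{0,n+1}$ [9]. We pull back the universal curve and take the minimal resolution. We obtain a smooth rational surface $\pi:S\to\mathbb P^1$ with reduced nodal fibers and $n+1$ disjoint sections. Let $D$ be the union of these sections and of the fibers over $\Sigma$. We denote by $D_\infty$ the last section, and by $\Phi$ the class of a fiber.

The representation $\rho$ defines a local system on $S\setminus D$. Let $\mathcal E$ be its Deligne extension for which the eigenvalues of the residues have real part in $[0,1[$. By Lemma 3.1, these eigenvalues are purely imaginary along the sections. So $\mathcal E$ restricts to the bundles of Section 3.1 on the fibers outside $\Sigma$.

Let $D_i$ and $D_j$ be two components of a fiber, which meet at a node. The quotient of the loops around $D_i$ and $D_j$ is the vanishing cycle. It is a simple closed curve in a nearby fiber. Let $(\lambda,\lambda')$ be a joint eigenvalue of $(\Gamma_i,\Gamma_j)$ at the node. By Lemma 3.1, the real part of $\lambda-\lambda'$ is an integer, so $\mathrm{Re}\,\lambda=\mathrm{Re}\,\lambda'$.

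This has two consequences. First, $\mathrm{Re}\,\mathrm{Tr}(\Gamma_i)$ is the same on all the components of a fiber. So the real part of (8) shows that $c_1(\mathcal E)$ is a real multiple of $\Phi$.

Secondly, let $D_i$ be a component of a fiber, carrying $k$ nodes. Then $D_i^2+k=D_i\cdot\Phi=0$, and the real part of (10) gives:
$$\deg\mathcal E_{i,\lambda}=-(\mathrm{Re}\,\lambda)\,m_{i,\lambda}\,(D_i^2+k)=0.$$
So only the sections contribute to (11). The rational number $\mathrm{ch}_2(\mathcal E)$ is then purely imaginary, hence zero.

Put $\mathcal F=\mathcal E(-D_\infty)$. We have $\chi(\mathcal O_S(-D_\infty))=0$, $\Phi\cdot D_\infty=1$ and $\Phi\cdot K_S=-2$. The Riemann-Roch theorem gives:
$$\chi(\mathcal F)=\mathrm{rk}(\mathcal E)\,\chi(\mathcal O_S(-D_\infty))-c_1(\mathcal E)\cdot\big(D_\infty+\tfrac12K_S\big)+\mathrm{ch}_2(\mathcal E)=0.$$
By Lemma 3.2 and semicontinuity, $\mathcal F$ has no cohomology on the general fiber. So the torsion free sheaf $\pi_*\mathcal F$ is zero, and $R^1\pi_*\mathcal F$ is a torsion sheaf of length $-\chi(\mathcal F)=0$. By base change, $H^1(\mathcal E_A(-\infty))=0$. As $\mathcal E_A$ has degree zero, $H^0(\mathcal E_A(-\infty))$ is also zero. $\square$

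### 3.4 Deformation of the monodromy.

**Proof of Theorem 3.1:** We move the base point to $(0,\mu_n)$. Then $F=\pi_1(\mathbb C\setminus\mu_n,0)$, and the conjugation by $\gamma$ on $F$ is induced by a rotation $h$ of the plane. The loop $g_n$ is still freely homotopic to a large circle. Put $B=\rho(\gamma)$.

By Proposition 3.1, we can trivialize $\mathcal E_{\mu_n}$ by its fiber $E$ at $0$. The connection becomes $d-\Omega$, where:
$$\Omega=\sum_{\zeta\in\mu_n}K_\zeta\,\frac{dw}{w-\zeta},\qquad K_\zeta\in\mathrm{End}(E).$$
The residue at infinity $K=\sum_\zeta K_\zeta$ has purely imaginary eigenvalues.

For $g\in F$ we have $\rho(h_*g)=B\rho(g)B^{-1}$. So $B$ extends to an isomorphism $\mathbb L_{\mu_n}\to h^*\mathbb L_{\mu_n}$, and then to an isomorphism of the extended bundles. A morphism of trivial bundles on $\mathbb P^1$ is constant. Thus $h^*\Omega=B\Omega B^{-1}$.

For $s\in[0,1]$, let $\rho_s$ be the monodromy representation of $F$ given by $d-s\Omega$. It also satisfies $\rho_s(h_*g)=B\rho_s(g)B^{-1}$. So it extends to the subgroup $F\rtimes\langle\gamma\rangle$ of $B_{1,n}$, with $\rho_s(\gamma)=B$. This subgroup contains $\delta=\gamma g_1^{-1}$. The operator $\rho_s(\delta)$ is continuous in $s$, and:
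$$\rho_0(\delta)=B,\qquad\rho_1(\delta)=\rho(\delta).$$

By (7), we have $\rho_s(\delta)^n=B^n\rho_s(g_n)^{-1}$. The two factors commute, because $\gamma^n$ is central. The second one has the same eigenvalues as $\exp(\pm2\pi i\,sK)$, and these are positive. So the arguments of the eigenvalues of $\rho_s(\delta)$ lie in a finite subset of the circle which does not depend on $s$. By continuity, their multiplicities are constant. $\square$

We return to the rotation operators.

**Corollary 3.1** *Let $\mathcal C$ be braided and $x$ irreducible. For all objects $V,W$ of $\mathcal C$ and all $n\geq 2$, we have $\mathrm{ph}(R_{VW^\dagger,n})=\mathrm{ph}(R_{VW,n})$.*

**Proof:** Let $\tilde x\in\mathcal Z(\mathcal C)$ be the object $x$ with the half-braiding $b_{x,\cdot}$. The braiding of $\mathcal Z(\mathcal C)$ gives an action of $B_{1,n}$ on $W^\dagger\tilde x^n$. Hence it gives a representation $\rho$ on the Hilbert space $\mathrm{Hom}(\mathbf 1,VWx^n)$. The braid $g_j$ acts by the double braiding of $W^\dagger$ with $\tilde x^j$, which is:
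$$b_{x^j,W}\,c^\dagger_{W,x^j}=(c_{W,x^j}^*c_{W,x^j})^{-1}.$$
So $\rho$ is positive. By (5), we have $R_{VW,n}=\kappa\rho(\delta)$ and $R_{VW^\dagger,n}=\kappa\rho(\gamma)$. We conclude with Theorem 3.1. $\square$

## 4 The vanishing theorem and its applications.

We apply the two preceding sections to the part of the regular representation which is fixed by the twist.

### 4.1 The subspace fixed by the twist.

Let $\mathcal C$ be braided and $x\in\mathrm{Irr}$. We work in the finite von Neumann algebra $p_x\mathcal Mp_x$, and write $z_Y$ for $z_Y^x$. Let $e_x$ be the spectral projection of $\theta_x$ for the eigenvalue $1$. It is central in this algebra. By the mean ergodic theorem:
$$\tau(ae_x)=\lim_{N\to\infty}\frac1N\sum_{n=1}^N\tau(a\theta_x^n),\qquad a\in p_x\mathcal Mp_x.\tag{12}$$
By Lemma 1.1, the map $X\mapsto z_X$ extends to a morphism of algebras $f\mapsto z_f$ on the fusion algebra.

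**Proposition 4.1** *The map $f\mapsto z_fe_x$ preserves the involution, and $|\tau(z_fe_x)|\leq C_x\|f\|_2$ for all $f$ in the fusion algebra.*

**Proof:** Using (3), (12) and Corollary 3.1, we have for all objects $V,W$ of $\mathcal C$:
$$\tau(z_Vz_{W^\dagger}e_x)=\tau(z_Vz_We_x).$$
Let $X$ be an object, and put $u=z_Xe_x$ and $v=z_{\bar X}e_x$. These elements are central, and $u^*=z_{\bar X^\dagger}e_x$, $v^*=z_{X^\dagger}e_x$. The last equality gives:
$$\tau(uu^*)=\tau(uv)=\tau(vv^*).$$
In particular $\tau(uv)$ is real, and:
$$\|u^*-v\|_2^2=\tau(uu^*)+\tau(vv^*)-2\,\mathrm{Re}\,\tau(uv)=0.$$
This proves the first assertion.

For $f=\sum_Zf_Z[Z]$, formula (3) and Proposition 2.2 give:
$$|\tau(z_f\theta_x^n)|\leq\sum_Z|f_Z|\,|\mathrm{ph}(R_{Z,n})|+O(1/n)\leq C_x\|f\|_2+O(1/n).$$
The second assertion follows from (12). $\square$

We can now prove our main result:

**Theorem 4.1** *Let $\mathcal C$ be an infinite rigid C\*-tensor category which admits a braiding. Then $\beta_n^{(2)}(\mathcal C)=0$ for all $n\geq 0$.*

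**Proof:** Let $x\in\mathrm{Irr}$, and let $e$ be a projection satisfying (2). Then $e\leq e_x$. By Proposition 1.1, we only have to show that $\tau(e)=0$.

Let $\Lambda$ be a non-empty finite subset of $\mathrm{Irr}$, stable under conjugation, and put $X=\bigoplus_{Z\in\Lambda}Z$. The element $[X]$ of the fusion algebra is self-adjoint. By Proposition 4.1, so is $z_Xe_x$. Let $\nu_0$ be the spectral measure of $[X]$ in $p_{\mathbf 1}\mathcal Mp_{\mathbf 1}$, and $\nu$ that of $z_Xe_x$ in $e_x\mathcal Me_x$, both with respect to $\tau$. They are finite measures on $\mathbb R$ with compact support.

Proposition 4.1, applied to $f=P([X])$, gives for every polynomial $P$:
$$\Big|\int P\,d\nu\Big|\leq C_x\Big(\int|P|^2\,d\nu_0\Big)^{1/2}.$$
By the Weierstrass theorem, this inequality holds for the continuous functions. By dominated convergence, it holds for the characteristic function of the point $d(X)$. On the other hand, the Chebyshev inequality gives:
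$$\nu_0(\{d(X)\})\leq\frac{\|[X]\|_2^2}{d(X)^2}=\frac{|\Lambda|}{d(X)^2}\leq\frac1{|\Lambda|}.$$
As $z_Xe=d(X)e$, we obtain:
$$\tau(e)\leq\nu(\{d(X)\})\leq C_x|\Lambda|^{-1/2}.$$
The constant $C_x$ does not depend on $\Lambda$, and $\Lambda$ can be taken arbitrarily large. So $\tau(e)=0$. $\square$

**Remark:** The hypothesis that $\mathcal C$ is infinite is necessary, since $\beta_0^{(2)}(\mathcal C)$ is the inverse of $\sum_{Z\in\mathrm{Irr}}d(Z)^2$ [19]. Our proof uses the braiding itself. It gives no result for a category which only has commutative fusion rules.

### 4.2 Compact quantum groups.

Let $G$ be a non-trivial simply connected compact semisimple Lie group, and $q>0$. The category $\mathrm{Rep}\,G_q$ of its Drinfeld-Jimbo deformation is an infinite rigid C\*-tensor category, braided by the universal $R$-matrix (see [15]). So we have:

**Corollary 4.1** *All the $L^2$-Betti numbers of $\mathrm{Rep}\,G_q$ are zero. The same is true for its infinite full rigid C\*-tensor subcategories.*

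For a compact quantum group $\mathbb G$ of Kac type, the $L^2$-Betti numbers of the discrete dual $\widehat{\mathbb G}$ are equal to those of $\mathrm{Rep}\,\mathbb G$ [11]. The braidings of $\mathrm{Rep}\,\mathbb G$ correspond to the coquasitriangular structures on the Hopf algebra $\mathrm{Pol}(\mathbb G)$. Thus:

**Corollary 4.2** *Let $\mathbb G$ be a compact quantum group of Kac type. If $\mathrm{Pol}(\mathbb G)$ is infinite dimensional and coquasitriangular, then $\beta_n^{(2)}(\widehat{\mathbb G})=0$ for all $n\geq 0$.*

**Example:** The free orthogonal quantum groups $O_N^+$, for $N\geq 2$, and the quantum permutation groups $S_N^+$, for $N\geq 4$, satisfy these hypotheses. We recover the results of [22], [3] and [11] for these quantum groups, without using a resolution.

### 4.3 Some categories without braiding.

Morita equivalent categories have the same $L^2$-Betti numbers [19, Proposition 7.4]. Moreover, if all the $L^2$-Betti numbers of an almost normal subcategory are zero, then so are those of the whole category [21, Theorem 3.8]. With Theorem 4.1, we deduce:

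**Corollary 4.3** *Let $\mathcal C$ be a rigid C\*-tensor category. Assume that $\mathcal C$ has an almost normal subcategory which is Morita equivalent to an infinite braided rigid C\*-tensor category. Then $\beta_n^{(2)}(\mathcal C)=0$ for all $n\geq 0$.*
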